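\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\hr}{\mathcal H}
\newcommand{\zz}{\mathbb Z}
\newcommand{\idn}{\mathbf 1}
\newcommand{\s}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1:} }

\title{The Shannon-McMillan-Breiman Theorem for\\
Quantum Lattice Systems over Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an individual version of the quantum Shannon-McMillan theorem. For
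every invariant state of a quantum spin system over a countably infinite
amenable group, the normalized logarithms of the local density operators
converge almost uniformly along every tempered F\o lner sequence. On
$\zz^\nu$ they also converge along boxes of arbitrary shape. A version for
ergodic states allows infinite dimensional spins of finite entropy. For
increasing boxes we show moreover that typical subspaces with the full
equipartition property can be chosen nested.
\end{abstract}

\section{Introduction}

For an ergodic process with finite alphabet and entropy rate $h$, the theorem
of Shannon and McMillan says that a word of length $n$ has probability about
$e^{-nh}$ unless it lies in an exceptional set of small measure. This is the
\emph{asymptotic equipartition property} (AEP). The exceptional set changes
with $n$. Breiman \cite{breiman} proved that one exceptional set serves for
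all large $n$: the information per letter tends to $h$ almost surely. After
work of Kieffer \cite{kieffer} and of Ornstein and Weiss \cite{ow},
Lindenstrauss \cite{lin} extended this to all amenable groups, with tempered
F\o lner sequences in place of intervals. Weiss \cite{weiss} showed that
neither ergodicity nor a growth condition on the sequence is needed.

In a quantum lattice system the information per site of a finite region $F$
is the operator $-\frac1{|F|}\log D_F$, where $D_F$ is the local density
operator. We prove that these operators converge \emph{almost uniformly},
which is the standard noncommutative form of almost sure convergence
\cite{lance}. The result has the generality of the classical one: it holds for
every countably infinite amenable group, every tempered F\o lner sequence and
every invariant state. For increasing boxes in $\zz^\nu$ we prove a second
form of Breiman's theorem, which involves only local projectors: the typical
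subspaces can be nested without giving up any part of the AEP.

The quantum Shannon-McMillan theorem for ergodic states on $\zz^\nu$ is due to
Bjelakovi\'c, Kr\"uger, Siegmund-Schultze and Szko\l a \cite{bkss}, who built
on work of Hiai and Petz \cite{hp}. It treats one box at a time. An extension
to amenable groups is suggested at the end of \cite{bkss}, and Theorem
\ref{SMB} confirms it. Hiai and Petz \cite{gibbs} had earlier proved
convergence theorems in the GNS representation for ergodic Gibbs states, where
$\log D_F$ can be compared with a local Hamiltonian. For a general state no
such comparison is available. Neshveyev and St\o rmer \cite{ns} treated
tracial states of asymptotically abelian systems. Ogata \cite{ogata} gave a
proof through the variational principle which also covers AF systems. These
two results again concern one region at a time.

The closest predecessor of Breiman type is the sequel \cite{chained} to
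\cite{bkss}. For $\nu=1$ it constructs chained typical projectors of the right
dimension. Only part of the AEP is obtained there, namely an upper bound for
the probabilities in one particular decomposition into minimal projectors.
Theorem \ref{chain} gives both bounds, for all minimal projectors and in every
dimension $\nu$. Statements about many regions at once are not automatic in
quantum theory; Collins \cite{collins} has shown that a natural form of
simultaneous typicality fails even for product states.

Noncommutative individual ergodic theorems go back to Lance \cite{lance} and
Yeadon \cite{yeadon}, and the $L^p$ theory, including several parameters, to
Junge and Xu \cite{jx}. Cadilhac and Wang \cite{cw} treated amenable groups
along so-called admissible F\o lner sequences, a more restrictive class than
the tempered ones; see also \cite{bhks} for state preserving actions. We need
only an $L^2$ maximal inequality, and we prove it for all tempered sequences.

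Our proof of almost uniform convergence is a sandwich argument in the spirit
of Algoet and Cover \cite{ac}. As in \cite{yeadon}, stopping times are
replaced by decompositions $\sum_F\phi_F\le\Psi$ of the state $\Psi$, and we
must control the information of each $\phi_F$ on its own region $F$. For the
upper bound we estimate the dimension of spectral subspaces of local ergodic
averages, following \cite{ogata}. The lower bound is the main difficulty,
since the classical proofs condition on an infinite past or use a covering
argument. The following observations take their place.

a) The conditional information of one site has a second moment bounded
independently of the conditioning region. Suitable averages of these operators
therefore have a weak limit in the GNS space. Its ergodic sums bound from
below the entropy of \emph{every} component of $\Psi$ on \emph{every} finite
region (Lemma \ref{lower}).

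b) Shulman's $L^2$ argument for tempered sequences (see \cite{tempelman})
needs little more than positivity of inner products, so it can be carried out
in the natural cone of modular theory (Lemma \ref{maximal}).

c) Projectors of small dimension on dyadic boxes can be enlarged until they
all commute, at negligible cost in dimension. This leads to the nested
subspaces (Proposition \ref{converse}).

\section{The Main Results}

We first fix the setting; see \cite{br,op} for background. Let $G$ be a
countably infinite amenable group. Let $\A=\bigoplus_jM_{d_j}(\mathbb C)$ act
on $\mathbb C^d$, $d=\sum_jd_j$. For finite $\Lambda\subset G$ put
$\A_\Lambda=\bigotimes_{g\in\Lambda}\A$, and let $\tr_\Lambda$ be the trace on
$(\mathbb C^d)^{\otimes\Lambda}$. We omit the index when it is clear. The
quasilocal algebra $\A^\infty$ is the norm closure of the union of the
$\A_\Lambda$. The translation $T(g)$ maps $\A_\Lambda$ onto $\A_{\Lambda g}$,
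so that $T(g)T(h)=T(hg)$. The restriction of a state $\sigma$ to $\A_\Lambda$
is denoted by $\sigma^{(\Lambda)}$, and $S$ is the von Neumann entropy.

A sequence $(F_n)$ of nonempty finite subsets of $G$ is a \emph{F\o lner
sequence} if $|gF_n\triangle F_n|/|F_n|\to0$ for all $g\in G$. It is
\emph{tempered} if for some constant $C$ and all $n$
\begin{equation}\label{tempered}
\Big|\bigcup_{k<n}F_k^{-1}F_n\Big|\le C|F_n|.
\end{equation}
Every F\o lner sequence has a tempered subsequence \cite{lin}. For
$G=\zz^\nu$ a \emph{box} is a set
$\Lambda(\mathbf n)=\prod_{i=1}^\nu\{0,\dots,n_i-1\}$. We consider two ways of
letting a region $F$ tend to infinity:
\begin{itemize}
\item[(T)] $(F_n)$ is a tempered F\o lner sequence and $\F_N=\{F_n: n\ge N\}$;
\item[(B)] $G=\zz^\nu$ and $\F_N=\{\Lambda(\mathbf n):\min_in_i\ge N\}$.
\end{itemize}
In both cases $F\to\infty$ refers to the decreasing collections $\F_N$, whose
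intersection is empty.

Let $\Psi$ be a translation invariant state, with local density operators
$D_\Lambda\in\A_\Lambda$. It is \emph{ergodic} if it is extreme among the
invariant states. Its \emph{mean entropy} is
\begin{equation}\label{mean}
s(\Psi)=\lim_{n}\frac{S(\Psi^{(F_n)})}{|F_n|}
=\inf_K\frac{S(\Psi^{(K)})}{|K|},
\end{equation}
where $(F_n)$ is any F\o lner sequence and $K$ runs through the nonempty
finite sets (this is reproved below). We put
\[
I_F=-\frac1{|F|}\log D_F,\qquad\text{with the convention }\log0=0 .
\]
Let $(\hr,\pi,\Omega,U)$ be the GNS representation of $\Psi$. We drop $\pi$
from the notation and extend $\Psi$ and $T(g)=U_g\,\cdot\,U_g^*$ to
$\M=\pi(\A^\infty)''$. Let $\Z$ be the algebra of translation invariant
elements of the centre of $\M$. If $\Psi$ is ergodic, then $\Z=\mathbb C\idn$.

\begin{theorem}[Quantum Shannon-McMillan-Breiman Theorem]\label{SMB}
Let $\Psi$ be a translation invariant state on $\A^\infty$. There is an
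operator $\s\in\Z$ with $0\le\s\le\log d$ and $\Psi(\s)=s(\Psi)$ such that
\begin{enumerate}
\item $\Psi\big((I_{F_n}-\s)^2\big)\to0$ for every F\o lner sequence $(F_n)$;
\item in cases \textup{(T)} and \textup{(B)}, for every $\eps>0$ there is a
projector $e\in\M$ with $\Psi(e)\ge1-\eps$ and
\[
\lim_{F\to\infty}\|(I_F-\s)\,e\|=0 .
\]
\end{enumerate}
If $\Psi$ is ergodic, then $\s=s(\Psi)\idn$.
\end{theorem}

For ergodic $\Psi$ and $\delta>0$, let $p_F(\delta)$ be the spectral projector
of $D_F$ for the open interval
\[
\big(e^{-|F|(s(\Psi)+\delta)},\,e^{-|F|(s(\Psi)-\delta)}\big).
\]

\noindent\textbf{Remark:} \emph{Item 1 gives $\Psi(p_{F_n}(\delta))\to1$. This
is the theorem of \cite{bkss}, now for all amenable groups and all F\o lner
sequences. The projector $e$ constructed in item 2 lies below the support of
$\Psi$, so the convention for $\log 0$ plays no role, and
$\|(\idn-p_F(\delta))e\|\to0$ for all $\delta$. Thus a single subspace of high
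probability is asymptotically contained in all the typical subspaces. For
commutative $\A$, item 2 is almost sure convergence, by Egorov's theorem.}
\medskip

In this form the result does not need finite dimensional spins.

\begin{theorem}\label{infinite}
Let $\K$ be a separable Hilbert space and
$\A_\Lambda=\mathcal B(\K^{\otimes\Lambda})$. Let $\Psi$ be an ergodic state
whose local restrictions are given by density operators, and suppose that the
entropy of a single site is finite. Then the limit in \eqref{mean} exists and
does not depend on the F\o lner sequence. For every tempered F\o lner sequence
and every $\eps>0$ there is a projector $e\in\M$ with $\Psi(e)\ge1-\eps$ and
\[
\lim_{n\to\infty}\|(\idn-p_{F_n}(\delta))\,e\|=0\qquad\text{for all }\delta>0.
\]
\end{theorem}

The projector $e$ is not local, and the containment is only asymptotic. Our
next theorem has neither of these features. From here on $\A$ is again finite
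dimensional.

\begin{theorem}[Nested Typical Subspaces]\label{chain}
Let $G=\zz^\nu$, let $\Psi$ be ergodic with mean entropy $s$, and let
$\Lambda_1\subsetneq\Lambda_2\subsetneq\cdots$ be boxes all of whose sides
tend to infinity. For every $\delta\in(0,1)$ there are $N$ and projectors
$p_n\in\A_{\Lambda_n}$, $n\ge N$, such that for all $n\ge N$
\begin{enumerate}
\item $p_{n+1}\le p_n$, and $p_n$ is the smallest projector in
$\A_{\Lambda_n}$ with this property,
\item $\Psi(p_n)\ge1-\delta$,
\item every minimal projector $p\in\A_{\Lambda_n}$ with $p\le p_n$ satisfies
\[
e^{-|\Lambda_n|(s+\delta)}<\Psi(p)<e^{-|\Lambda_n|(s-\delta)},
\]
\item $e^{|\Lambda_n|(s-\delta)}<\tr_{\Lambda_n}p_n<e^{|\Lambda_n|(s+\delta)}$.
\end{enumerate}
\end{theorem}

Items 2--4 are the three assertions of \cite{bkss}. By item 1, an observer who
measures $p_N,p_{N+1},\dots$ in turn obtains the answer ``typical'' every
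time, with probability at least $1-\delta$. The main step in the proof is a
converse to data compression which covers all block sizes at once. Here
$\bigvee$ denotes the projector onto the linear span of the ranges.

\begin{proposition}\label{converse}
In the situation of Theorem \ref{chain}, for all $\gamma,\eps>0$ there is an
$N$ with the following property. If $M\ge N$ and $q_n\in\A_{\Lambda_n}$,
$N\le n\le M$, are projectors with
$\tr_{\Lambda_n}q_n\le e^{|\Lambda_n|(s-\gamma)}$, then
\[
\Psi\Big(\bigvee_{n=N}^Mq_n\Big)\le\eps .
\]
\end{proposition}

\section{Proofs of the Main Results}

Lemmas \ref{upper} and \ref{lower} bound the entropy of a region from above
and from below by ergodic averages. Lemmas \ref{maximal}--\ref{negligible}
contain the ergodic theory, and they do not use that $d$ is finite. Together
these lemmas give Theorem \ref{SMB}, from which Theorem \ref{infinite} follows
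by truncation. Proposition \ref{converse} and Theorem \ref{chain} are proved
last.

We begin with some standard facts. For $b\in\M$ put
$A_Fb=\frac1{|F|}\sum_{g\in F}T(g)b$, and let $E$ be the projector onto the
invariant vectors in $\hr$. Let $b$ be local. Along any F\o lner sequence
$A_Fb\,\Omega\to Eb\,\Omega$ by the mean ergodic theorem, and
$\|[A_Fb,c]\|\to0$ for all local $c$. Hence $A_Fb$ converges strongly to an
operator $\bar b\in\Z$ with $\bar b\,\Omega=Eb\,\Omega$. In particular
$E\hr=\overline{\Z\Omega}$. The state $\Psi$ is faithful on $\Z$, and it is
ergodic if and only if $\bar b=\Psi(b)\idn$ for all local $b$.

We use Klein's inequality $S(\sigma)\le\sigma(-\log\rho)$ for invertible
density operators $\rho$, and strong subadditivity in the following form. If
$W$ is a totally ordered finite set of sites and $B\subset W$, then
\begin{equation}\label{ssa}
\sum_{g\in B}\Big(S(\sigma^{(W_{\le g})})-S(\sigma^{(W_{<g})})\Big)
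\le S(\sigma^{(B)}).
\end{equation}

A positive functional $\phi\le\Psi$ will be called a \emph{component} of
$\Psi$. It has the form $\phi(b)=\langle x_\phi\Omega,b\,\Omega\rangle$ with a
unique $x_\phi\in\M'$, $0\le x_\phi\le\idn$. Suppose $m=\phi(\idn)>0$ and put
$\sigma=\phi/m$. The relative entropy
\begin{equation}\label{rel}
R(\Lambda)=\sigma(-\log D_\Lambda)-S(\sigma^{(\Lambda)})
\quad\text{increases with $\Lambda$, and}\quad 0\le R(\Lambda)\le\log\tfrac1m .
\end{equation}
The last inequality follows from $\sigma\le\Psi/m$ and operator monotonicity
of the logarithm. Spectral projectors are written $\chi(\cdot)$.

Fix a F\o lner sequence $(K_j)$ and put
\[
a_j=-\frac1{|K_j|}\log\frac{D_{K_j}+d^{-|K_j|}\idn}{2},
\qquad\text{so that }0\le a_j\le\log 2d .
\]

\begin{lemma}\label{upper}
\begin{enumerate}
\item Fix $j$ and let $H_F=\frac1{|F|}\sum_{h:\,K_jh\subset F}T(h)a_j\in\A_F$.
Along any F\o lner sequence, $\|H_F-A_Fa_j\|\to0$ and
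\[
S(\sigma)\le|F|\big(\sigma(H_F)+o(1)\big)
\]
uniformly over all states $\sigma$ on $\A_F$.
\item There is an $\s\in\Z$ with $0\le\s\le\log d$ and $\Psi(\s)=s(\Psi)$ such
that $\bar a_j\ge\s$, $\Psi(\bar a_j-\s)\to0$, and
$\Psi(zI_{K_j})\to\Psi(z\s)$ for all $z\in\Z$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{upper}} Let $K$ be finite and nonempty. Each point of $F$ lies
in $Kh$ for exactly $|K|$ elements $h\in G$. Summing \eqref{ssa} with $W=F$
and $B=Kh\cap F$ gives
\begin{equation}\label{shearer}
S(\sigma)\le\frac1{|K|}\sum_{h\in K^{-1}F}S(\sigma^{(Kh\cap F)}).
\end{equation}
The sets $K^{-1}F$ and $\{h:Kh\subset F\}$ both differ from $F$ by $o(|F|)$
points, and each entropy on the right is at most $|K|\log d$. For invariant
states this proves \eqref{mean}. Taking $K=K_j$ and applying Klein's
inequality to the terms with $Kh\subset F$, we obtain item 1.

Let $0\ne z\in\Z$ with $0\le z\le\idn$, and put $m=\Psi(z)$. The state
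$\sigma=\Psi(z\,\cdot)/m$ is invariant. Klein's inequality and \eqref{rel} give
\[
S(\sigma^{(K_j)})\le|K_j|\,\sigma(a_j)\le|K_j|\,\sigma(I_{K_j})+\log2
\le S(\sigma^{(K_j)})+\log\tfrac2m .
\]
By \eqref{mean}, both $\Psi(z\bar a_j)=\Psi(za_j)$ and $\Psi(zI_{K_j})$ tend to
$m\,s(\sigma)$, and $\Psi(z\bar a_j)\ge m\,s(\sigma)$ for all $j$. Let $\s$ be
a weak cluster point of the bounded sequence $(\bar a_j)$. Then
$\Psi(z\s)=m\,s(\sigma)$ for every such $z$, and item 2 follows.\qed

\medskip
The next lemma is the central step.

\begin{lemma}\label{lower}
There is a vector $\eta$ in the norm closure of
$\{b\,\Omega: b=b^*\text{ local}\}$ such that $E\eta=\s\Omega$ and, for every
finite $F\subset G$ and every component $\phi$ with $m=\phi(\idn)>0$,
\begin{equation}\label{tangent}
\sum_{g\in F}\langle x_\phi\Omega,U_g\eta\rangle
\le m\,S(\phi^{(F)}/m)+m\log\tfrac1m .
\end{equation}
\end{lemma}

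\pf{Lemma \ref{lower}} Order $K=K_j$ in any way. For $k\in K$ put
\[
J_k=\log D_{K_{<k}}-\log D_{K_{\le k}}\quad(D_\emptyset=1),\qquad\text{and let}
\qquad b_j=\frac1{|K|}\sum_{k\in K}T(k^{-1})J_k .
\]

We claim that $\Psi(J_k^2)\le2d$. (Bounds of this kind are familiar in quantum
information theory, cf.\ \cite{df}.) Let $\rho=D_{K_{\le k}}$ and
$\tau=D_{K_{<k}}\otimes\idn$. Then $\tr\tau=d$ and $\rho\le d\tau$. The latter
follows for a pure state from the Schmidt decomposition and the Cauchy-Schwarz
inequality, and then in general by linearity. Let $\lambda_i,\mu_l$ be the
nonzero eigenvalues of $\rho,\tau$, with orthonormal eigenvectors $u_i,v_l$.
Each $u_i$ lies in the support of $\tau$. Since $(\log t)^2\le t+1/t$,
\[
\Psi(J_k^2)=\sum_{i,l}\lambda_i|\langle u_i,v_l\rangle|^2
\Big(\log\frac{\mu_l}{\lambda_i}\Big)^2
\le\tr\tau+\tr\big(\rho\,\rho^{1/2}\tau^{-1}\rho^{1/2}\big)\le2d .
\]

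Hence $\|b_j\Omega\|\le\sqrt{2d}$, and a subsequence of $(b_j\Omega)$ converges
weakly to a vector $\eta$. The set in the lemma is convex, so $\eta$ lies in
its norm closure. For $z\in\Z$ the sum defining $\Psi(zb_j)$ telescopes to
$\Psi(zI_{K_j})$, which tends to $\Psi(z\s)$. Thus $E\eta=\s\Omega$.

Now let $\sigma=\phi/m$. Substituting $h=k^{-1}g$ we get
\begin{equation}\label{windows}
\sum_{g\in F}\sigma(T(g)b_j)
=\frac1{|K|}\sum_{h\in K^{-1}F}\ \sum_{k\in K:\,kh\in F}\sigma(T(h)J_k).
\end{equation}
Fix $h$ and give $W=Kh$ the order of $K$. For $g=kh$, invariance of $\Psi$ and
\eqref{rel} yield
\[
\sigma(T(h)J_k)=\big(S(\sigma^{(W_{\le g})})-S(\sigma^{(W_{<g})})\big)
+\big(R(W_{\le g})-R(W_{<g})\big).
\]
Sum this over $g\in F\cap W$. By \eqref{ssa} the first brackets contribute at
most $S(\sigma^{(F\cap W)})$. The second brackets are nonnegative for all
$g\in W$, so they contribute at most $R(W)\le\log\frac1m$.

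Let $j\to\infty$ with $F$ fixed. The number of terms $h$ in \eqref{windows} is
$|F^{-1}K|=(1+o(1))|K|$. The number of those with $F\subset Kh$ is
$|\bigcap_{g\in F}g^{-1}K|=(1-o(1))|K|$. So the upper limit of
\eqref{windows} is at most $S(\sigma^{(F)})+\log\frac1m$. Since
$\phi(T(g)b_j)=\langle x_\phi\Omega,U_gb_j\Omega\rangle$, this proves
\eqref{tangent}.\qed

\medskip
From now until the end of the proof of Theorem \ref{SMB} we are in case (T)
or (B). A \emph{decomposition} is a family of components
$(\phi_F)_{F\in\F_1}$, only finitely many of them nonzero, with
$\sum_F\phi_F\le\Psi$. Case (B) of the following inequality is in essence
known \cite{jx}; we include a short proof.

\begin{lemma}\label{maximal}
There is a constant $C_0$, equal to $8^\nu$ in case \textup{(B)}, such that
for every decomposition and every self-adjoint $b\in\M$
\[
\Big|\sum_F\phi_F(A_Fb)\Big|\le C_0\|b\,\Omega\| .
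\]
\end{lemma}

\pf{Lemma \ref{maximal}} Let $p\in\M$ be the support of $\Psi$. On $p\hr$ the
vector $\Omega$ is cyclic and separating for $p\M p$, whose commutant is
$\M'p$. The $U_g$ leave $p\hr$ invariant and commute with the modular operator
$\Delta$. We use the natural cone $\mathcal P$, the closure of
$\Delta^{-1/4}\M'_+\Omega$ \cite[Section 2.5.4]{br}. It is invariant under the
$U_g$, and any two of its elements have a nonnegative inner product. In
particular $\|\xi\|\le\|\xi+\xi'\|$ for $\xi,\xi'\in\mathcal P$.

Put $\xi_F=\Delta^{-1/4}x_{\phi_F}\Omega$ and $\zeta=\Delta^{1/4}pbp\,\Omega$.
The vectors $\xi_F$ and $\Omega-\sum_F\xi_F$ lie in $\mathcal P$. As $b$ is
self-adjoint, $\|\Delta^{1/2}pbp\,\Omega\|=\|pbp\,\Omega\|$, and so
$\|\zeta\|\le\|b\,\Omega\|$. With $V_F=\frac1{|F|}\sum_{g\in F}U_g$ we have
$\phi_F(A_Fb)=\langle V_F^*\xi_F,\zeta\rangle$. It therefore suffices to show
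$\|\sum_FV_F^*\xi_F\|\le C_0$.

\emph{Case} (T). Label each set $F$ by one index $n$ with $F=F_n$, and let
$L_n$ be the union in \eqref{tempered}. For $k<n$ the operator $V_nV_k^*$ is a
combination of the $U_g$, $g\in L_n$, with coefficients in $[0,1/|F_n|]$. Hence
\[
\sum_{k<n}\langle V_n^*\xi_n,V_k^*\xi_k\rangle
\le\frac1{|F_n|}\sum_{g\in L_n}\Big\langle\xi_n,U_g\sum_{k<n}\xi_k\Big\rangle
\le C\langle\xi_n,\Omega\rangle .
\]
Also $\|V_n^*\xi_n\|^2\le\|\xi_n\|^2\le\langle\xi_n,\Omega\rangle$ and
$\sum_n\langle\xi_n,\Omega\rangle\le1$. So $C_0=\sqrt{1+2C}$ will do.

\emph{Case} (B). Let $U$ be the unit shift in one coordinate and
$B_n=\frac1{2n+1}\sum_{|j|\le n}U^j$. Fix $r$, and let $c$ be the best constant
in
\[
\Big\|\sum_{i=1}^rB_{n_i}\xi_i\Big\|\le c\,\Big\|\sum_{i=1}^r\xi_i\Big\|
\qquad(n_i\ge0,\ \xi_i\in\mathcal P).
\]
Clearly $c\le r$. For $k\le n$ the coefficients of $B_nB_k$ are at most those
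of $2B_{2n}$. With $\xi=\sum_i\xi_i$ it follows that
\[
\Big\|\sum_iB_{n_i}\xi_i\Big\|^2
\le2\sum_i\sum_{j:\,n_j\le n_i}\langle\xi_i,B_{n_i}B_{n_j}\xi_j\rangle
\le4\Big\langle\sum_iB_{2n_i}\xi_i,\xi\Big\rangle\le4c\|\xi\|^2 .
\]
Thus $c\le4$. The coefficients of $\frac1n\sum_{j=0}^{n-1}U^{-j}$ are at most
those of $2B_{n-1}$, so these averages satisfy the same inequality with
constant $8$. Applying this to one coordinate after another gives
$\|\sum_FV_F^*\xi_F\|\le8^\nu\|\sum_F\xi_F\|\le8^\nu$.\qed

\medskip
The next lemma explains why no growth condition is needed. Note that $\F_1$ is
a collection of sets, so repetitions in $(F_n)$ are not counted.

\begin{lemma}\label{summable}
$\sum_{F\in\F_1}e^{-c|F|}<\infty$ for every $c>0$.
\end{lemma}

\pf{Lemma \ref{summable}} Case (B) is clear. In case (T) we show that the
number of sets $F\in\F_1$ with $|F|\le m$ is $e^{o(m)}$. Since $G$ is infinite,
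$|F_n|\to\infty$. Applying \eqref{tempered} to the last $n$ with $|F_n|\le m$,
we see that all these sets lie in one set $Y$ with $|Y|\le(C+1)m$.

Fix $\kappa>0$ and a finite set $K$ containing the identity, and put
$L=K^{-1}K$. Let $X$ be a maximal set such that the translates $Kx$, $x\in X$,
are disjoint and contained in $Y$. Then $|X|\le|Y|/|K|$. If
$Lg\subset F\subset Y$, then $Kg$ meets some $Kx$, so $x\in Lg\subset F$ and
$g\in Lx$. Therefore both $F$ and $L(X\cap F)\cap Y$ lie between
$\{g:Lg\subset F\}$ and $LF$. Apart from a number of exceptions that does not
depend on $m$, the latter two sets differ by at most $\kappa m$ points. So $F$
is determined by a subset of $X$ and a subset of $Y$ with at most $\kappa m$
elements. As $\kappa$ and $1/|K|$ can be taken arbitrarily small, the claim
follows.\qed

\medskip
For a family $(y_F)_{F\in\F_1}$ of self-adjoint elements of $\M$ define
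\[
\N(y_F)=\lim_{N\to\infty}\ \sup\sum_{F\in\F_N}\phi_F(y_F)\ \in[0,\infty],
\]
the supremum being taken over all decompositions. The functional $\N$ is
monotone, subadditive and positively homogeneous. The following properties are
immediate, the second by the Cauchy-Schwarz inequality:
\begin{itemize}
\item[(N1)] $\limsup_F\Psi(y_F)\le\N(y_F)\le\limsup_F\|y_F\|$;
\item[(N2)] $\N(y_F)^2\le\N(y_F^2)$;
\item[(N3)] $\N(y)\le\Psi(y)$ for a constant family $y\ge0$;
\item[(N4)] $\N(y_F)=0$ if $y_F\ge0$ and $\sum_{F\in\F_N}\Psi(y_F)<\infty$ for
some $N$.
\end{itemize}
The proof of item 2 below is a variant of Yeadon's argument \cite{yeadon}.

\begin{lemma}\label{negligible}
\begin{enumerate}
\item $\N\big((A_Fb-\bar b)^2\big)=0$ for every local self-adjoint $b$.
\item Let $y_F\ge0$ and $\N(y_F)=0$. For every $\eps>0$ there is a projector
$e\in\M$ below the support of $\Psi$ with $\Psi(e)\ge1-\eps$ and
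$\|ey_Fe\|\to0$.
\end{enumerate}
\end{lemma}

\pf{Lemma \ref{negligible}} Put $y=b-\bar b$ and $w=A_{K_j}y$. For fixed $j$
the F\o lner property gives $\|A_Fy-A_Fw\|\to0$. Moreover
$(A_Fw)^2\le A_F(w^2)$. By Lemma \ref{maximal},
\[
\N\big((A_Fy)^2\big)\le C_0\|w^2\Omega\|\le C_0\|y\|\,\|A_{K_j}y\,\Omega\| .
\]
The right side tends to $0$ as $j\to\infty$. This proves item 1.

For item 2 choose $N_1<N_2<\cdots$ such that
$\sum_{F\in\F_{N_k}}\phi_F(y_F)\le\eps4^{-k}$ for all decompositions. Put
$\lambda_F=2^{-k}$ for $F\in\F_{N_k}\setminus\F_{N_{k+1}}$. Consider the
families of components $(\phi_F)_{F\in\F_{N_1}}$, now possibly infinite, with
\[
\sum_F\phi_F\le\Psi,\qquad\phi_F(y_F)\ge\lambda_F\,\phi_F(\idn)\quad
\text{for all }F.
\]
Order them termwise. Bounded increasing nets of positive functionals converge
in norm, so Zorn's lemma provides a maximal family. It satisfies
$\sum_F\phi_F(\idn)\le\sum_k2^k\eps4^{-k}=\eps$. Let $e$ be the support of
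$\psi=\Psi-\sum_F\phi_F$. Then $\Psi(\idn-e)\le\eps$.

The functional $\psi$ is given by the vector $\xi=x_\psi^{1/2}\Omega$, and
$e\hr=\overline{\M'\xi}$. For a contraction $w\in\M'$ the functional given by
$w\xi$ is dominated by $\psi$. If
$\langle w\xi,y_Fw\xi\rangle>\lambda_F\|w\xi\|^2$, we could add it to $\phi_F$,
contrary to maximality. Hence $ey_Fe\le\lambda_Fe$ for all $F\in\F_{N_1}$.\qed

\pf{Theorem \ref{SMB}} We show that in cases (T) and (B)
\begin{equation}\label{goal}
\N\big((I_F-\s)^2\big)=0 .
\end{equation}
Item 2 then follows from Lemma \ref{negligible}. Item 1 follows from (N1),
because every subsequence of a F\o lner sequence has a tempered subsequence.

\emph{Step 1: $\N(\s-I_F)=0$.} Let $\kappa>0$ and choose a local self-adjoint
$b$ with $\|b\,\Omega-\eta\|\le\kappa$. Let $(\phi_F)$ be a decomposition
supported on $\F_N$, and $m_F=\phi_F(\idn)$. Apply Lemma \ref{maximal} to
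$b-b'$, where $b'$ is local and self-adjoint and $b'\Omega\to\eta$. Together
with \eqref{tangent} and \eqref{rel} this gives
\begin{align*}
\sum_F\phi_F(A_Fb)
&\le C_0\kappa+\sum_F\frac1{|F|}\sum_{g\in F}
\langle x_{\phi_F}\Omega,U_g\eta\rangle\\
&\le C_0\kappa+\sum_F\phi_F(I_F)+\sum_F\frac{m_F}{|F|}\log\frac1{m_F}.
\end{align*}
We have $m\log\frac1m\le tm+e^{-t}$ for all $t>0$. With $t=\kappa|F|$ the last
sum is at most $\kappa+\sum_{F\in\F_N}e^{-\kappa|F|}$. By Lemma \ref{summable},
$\N(A_Fb-I_F)\le(C_0+1)\kappa$. Next, $\N(\bar b-A_Fb)=0$ by Lemma
\ref{negligible} and (N2). Finally, by (N2) and (N3),
\[
\N(\s-\bar b)\le\|(\s-\bar b)\Omega\|=\|E(\eta-b\,\Omega)\|\le\kappa .
\]
Adding the three estimates and letting $\kappa\to0$ completes the step.

\emph{Step 2: $\N\big((I_F-\s)_+^2\big)=0$.} Any two projectors $q,u$ satisfy
\begin{equation}\label{twoproj}
q\le(\idn-u)+\lambda\,quq+\lambda^{-1}\idn\qquad\text{for all }\lambda>0 .
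\end{equation}
Indeed, $\|qv\|^2\le\|uqv\|\,\|v\|+\|qv\|\,\|(\idn-u)v\|$ for every vector $v$,
whence $\|qv\|^2\le2\|uqv\|\,\|v\|+\|(\idn-u)v\|^2$.

Fix $t,\delta>0$ and $j$. With $H_F$ as in Lemma \ref{upper} put
\[
q_F=\chi(I_F>t+3\delta),\qquad u_F=\chi(H_F\le t+\delta),\qquad
z_j=\chi(\bar a_j\le t).
\]
If $u_F\neq0$, apply Lemma \ref{upper} to the state with density
$u_F/\tr u_F$. We obtain $\tr u_F\le e^{|F|(t+2\delta)}$ for large $F$, and so
\[
\Psi(q_Fu_Fq_F)\le e^{-|F|(t+3\delta)}\tr u_F\le e^{-\delta|F|}.
\]
By Lemma \ref{summable} and (N4), $\N(q_Fu_Fq_F)=0$. Since $\bar a_j$ is
central, $z_j(\idn-u_F)\le\delta^{-2}(H_F-\bar a_j)^2$. So
$\N(z_j(\idn-u_F))=0$ by Lemmas \ref{upper} and \ref{negligible}. Multiplying
\eqref{twoproj} by $z_j$ and letting $\lambda\to\infty$ gives $\N(z_jq_F)=0$.
By Lemma \ref{upper}, $\Psi\big(\chi(\s<t)(\idn-z_j)\big)\to0$ as
$j\to\infty$. Hence, by (N3),
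\begin{equation}\label{tail}
\N\big(\chi(\s<t)\,\chi(I_F>t+3\delta)\big)=0 .
\end{equation}

Let $L=1+\log d$. The operators $I_F$ and $\s$ commute, and
\[
(I_F-\s)_+^2\le16\delta^2
+L^2\sum_t\chi(\s<t)\,\chi(I_F>t+3\delta)+I_F^2\,\chi(I_F>L),
\]
where $t$ runs through the positive multiples of $\delta$ up to $L+\delta$.
For $|F|\ge2$ the expectation of the last term is at most
\[
d^{|F|}\sup_{r\ge L}r^2e^{-|F|r}=L^2e^{-|F|},
\]
which is summable. By (N4) and \eqref{tail} we get
$\N((I_F-\s)_+^2)\le16\delta^2$ for every $\delta>0$.

\emph{Step 3.} Since $I_F\ge0$ and $\s\le\log d$,
\[
(\s-I_F)_+^2\le(\log d)\big((\s-I_F)+(I_F-\s)_+\big).
\]
By Steps 1 and 2 and (N2), $\N$ vanishes on the right side. This proves
\eqref{goal}.\qed

\pf{Theorem \ref{infinite}} We may assume $\dim\K=\infty$. Let
$|1\rangle,|2\rangle,\dots$ be an eigenbasis of the one-site density operator.
Let $\K_1=\ell^2(\{0,\dots,k\})$ and $\K_2=\ell^2(\{0,k+1,k+2,\dots\})$. Define
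an isometry $V:\K\to\K_1\otimes\K_2$ by
\[
V|i\rangle=|i\rangle|0\rangle\quad(i\le k),\qquad
V|i\rangle=|0\rangle|i\rangle\quad(i>k).
\]
Applying $V$ at every site, we obtain a state
$\tilde\Psi=\Psi(V^*\cdot V)$ with local densities $\tilde D_F=VD_FV^*$. Let
$\Psi_1,\Psi_2$ be its restrictions to the first and second tensor factors.
The map $b\mapsto V^*bV$ commutes with translations and is multiplicative on
operators with disjoint supports. So the ergodicity criterion
$\Psi((A_Fb)^2)\to\Psi(b)^2$, for local self-adjoint $b$, passes to all these
states. Every decomposition of $\Psi$ induces one of $\tilde\Psi$, and every
decomposition of $\tilde\Psi$ induces one of $\Psi_1$. Thus a local family
with $\N=0$ for $\Psi_1$ has $\N=0$ for $\tilde\Psi$. Likewise $\N(y_F)=0$ for
$\tilde\Psi$ implies $\N(V^*y_FV)=0$ for $\Psi$.

Fix $\gamma>0$. The one-site density of $\Psi_2$ is diagonal, and its entropy
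tends to $0$ as $k\to\infty$, because that of $\Psi$ is finite. For large $k$
there is therefore an injective diagonal density $\tau$ on $\K_2$ such that
$h=-\log\tau$ has expectation at most $\gamma$. By subadditivity and the
Araki-Lieb inequality,
\[
|S(\Psi^{(F)})-S(\Psi_1^{(F)})|\le S(\Psi_2^{(F)})\le\gamma|F| .
\]
As $\gamma$ is arbitrary, the mean entropy $s$ of $\Psi$ exists. Also
$|s-s_1|\le\gamma$, where $s_1=s(\Psi_1)$.

Let $p_F$ be the typical projector $p_F(\gamma)$ of $\Psi_1$. Then
$\N(\idn-p_F)=0$, by \eqref{goal} and because the kernel of the local density
has expectation $0$. Let $v_F=\chi(A_Fh\le2\gamma)$, so that
$\tr v_F\le e^{2\gamma|F|}$. The translates of $h$ commute and form an
integrable ergodic process. Lindenstrauss's pointwise ergodic theorem
\cite[Theorem 1.2]{lin} says that the averages of such a process along a
tempered F\o lner sequence converge almost surely to the mean. Hence
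\[
\lim_{N\to\infty}\sup_{M}
\tilde\Psi\Big(\bigvee_{n=N}^M(\idn-v_{F_n})\Big)=0,
\qquad\text{and so}\qquad\N(\idn-v_F)=0 .
\]

Let $q_F^-=\chi(\tilde D_F\le e^{-|F|(s+5\gamma)})$ and $u_F=p_F\otimes v_F$.
Then $\N(\idn-u_F)=0$ and $\tr u_F\le e^{|F|(s+4\gamma)}$, so
$\tilde\Psi(q_F^-u_Fq_F^-)\le e^{-\gamma|F|}$. By \eqref{twoproj},
$\N(q_F^-)=0$.

Let $q_F^+=\chi(\tilde D_F\ge e^{-|F|(s-5\gamma)})$. Let $w_F$ be the range
projector of the partial trace of $v_Fq_F^+v_F$ over $\K_2^{\otimes F}$. Then
$v_Fq_F^+v_F\le w_F$ and
\[
\tr w_F\le\tr q_F^+\,\tr v_F\le e^{|F|(s_1-2\gamma)},\qquad\text{so}\qquad
\Psi_1(p_Fw_Fp_F)\le e^{-\gamma|F|}.
\]
For $0\le y\le\idn$ and a projector $p$ we have $y\le2pyp+2(\idn-p)$. Using
this twice,
\[
q_F^+\le4p_Fw_Fp_F+4(\idn-p_F)+2(\idn-v_F),
\]
and therefore $\N(q_F^+)=0$.

Returning to $\Psi$, we have shown $\N(\idn-p_F(5\gamma))=0$ for every
$\gamma>0$. It remains to apply Lemma \ref{negligible} to
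$y_F=\sum_{r\ge1}2^{-r}(\idn-p_F(1/r))$.\qed

\medskip
For the last two proofs let $G=\zz^\nu$, and let $\Psi$ be ergodic with mean
entropy $s$. Let $\kappa>0$. By Theorem \ref{SMB}, or by \cite{bkss}, there
are a power of two $l$ with $l^{-\nu}\le\kappa$ and a projector $\theta$ on
the cube $\{0,\dots,l-1\}^\nu$ such that
\[
\Psi(\theta)\ge1-\kappa,\qquad\tr\theta\le e^{l^\nu(s+\kappa)} .
\]
We call the translates $B$ of this cube by $l\zz^\nu$ \emph{blocks}, and write
$\theta_B$ for the translates of $\theta$. A \emph{pattern} $\omega$ on a
finite union $X$ of blocks selects $\theta_B$ or $\idn-\theta_B$ for each block
$B\subset X$. Let $\theta_\omega$ be the product of the selected projectors,
and $\beta(\omega)$ the total volume of the blocks for which $\idn-\theta_B$
is selected. Then
\begin{equation}\label{pattern}
\log\tr_X\theta_\omega\le|X|(s+\kappa)+\beta(\omega)\log d .
\end{equation}

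\pf{Proposition \ref{converse}} Below, $N$ is taken large in terms of
$\kappa$, $l$ and the sequence of boxes only. The projectors
\[
r_n=\bigvee_{k=N}^nq_k-\bigvee_{k=N}^{n-1}q_k\ \in\A_{\Lambda_n}
\]
are mutually orthogonal, and $\tr_{\Lambda_n}r_n\le\tr_{\Lambda_n}q_n$. We
have to bound $\sum_n\Psi(r_n)$.

\emph{Step 1: dyadic cells.} Replace each side length $a$ of $\Lambda_n$ by
the power of two in $[2\nu a,4\nu a)$, and call the resulting box $\Gamma_n$.
Then $|\Lambda_n|\ge c|\Gamma_n|$ with $c=(4\nu)^{-\nu}$. For each
$n\in[N,M]$ tile $W=\Gamma_M$ by translates of $\Gamma_n$, and call all these
tiles \emph{cells}. The $\Gamma_n$ increase with $n$, so any two cells are
nested or disjoint. For large $N$ every cell is a union of blocks. Distinct
shapes differ in volume by a factor of at least two. Hence $W$ contains at
most $3|W|/l^\nu\le3\kappa|W|$ cells and blocks altogether.

For a cell $Q$ let $q_Q$ be the join of all $T(x)r_n$ such that $Q$ is a
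translate of $\Gamma_n$ and $x+\Lambda_n\subset Q$. There are at most $|Q|^2$
such pairs $(x,n)$. For fixed $n$, at least half of the points $x\in W$ have
the property that $x+\Lambda_n$ lies in one cell of shape $\Gamma_n$. For
fixed $x$ the $T(x)r_n$ are orthogonal. Therefore
\begin{equation}\label{transfer}
\frac{|W|}2\sum_n\Psi(r_n)\le\sum_{x\in W}\Psi\Big(\bigvee_{Q\ni x}q_Q\Big).
\end{equation}

\emph{Step 2: commuting enlargements.} We define projectors $\hat q_Q\in\A_Q$
recursively, beginning with the smallest cells. Let $\mathcal C_Q$ be the
unital algebra generated by the $\theta_B$ with $B\subset Q$ and the
$\hat q_{Q'}$ with $Q'\subsetneq Q$. By induction it is abelian. Let
$\hat q_Q$ be the sum of the range projectors of $fq_Qf$, where $f$ runs
through the minimal projectors of $\mathcal C_Q$. Then $\hat q_Q$ commutes
with $\mathcal C_Q$, which continues the induction. Also $\hat q_Q\ge q_Q$,
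since $q_Qv=\sum_ffq_Qv$ and $fq_Q$ has the same range as $fq_Qf$.

Let $f$ be a minimal projector of $\mathcal C_Q$, and $\omega$ the pattern on
$Q$ with $f\le\theta_\omega$. Then
\[
\tr_Q(f\hat q_Q)=\operatorname{rank}(fq_Q)
\le\sum_{(x,n)}\operatorname{rank}\big(\theta_\omega\,T(x)r_n\big).
\]
For a given term let $X$ be the union of the blocks in $Q$ that do not meet
$x+\Lambda_n$. Dropping the other factors of $\theta_\omega$ cannot lower the
rank. So the term is at most
\[
\tr_{\Lambda_n}r_n\cdot\tr_X\theta_{\omega|X}\cdot d^{\,|Q|-|X|-|\Lambda_n|}.
\]
For large $N$, both $|Q|-|X|-|\Lambda_n|$ and $2\log|Q|$ are at most
$\kappa|Q|$. By \eqref{pattern}, with $\kappa'=\kappa(2+\log d)$,
\begin{equation}\label{cell}
\log\tr_Q(f\hat q_Q)\le|Q|(s+\kappa'-c\gamma)+\beta(\omega)\log d .
\end{equation}

\emph{Step 3: counting.} All the $\theta_B$, $B\subset W$, and all the
$\hat q_Q$ together generate an abelian algebra with $Z\le2^{3\kappa|W|}$
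minimal projectors. Let $f$ be one of them and $\omega_f$ its pattern on $W$.
Let $v(f)$ be the volume of the union of the cells $Q$ with $f\le\hat q_Q$.
The maximal cells of this kind are disjoint. Thus $f$ is dominated by a tensor
product which has one factor as in \eqref{cell} for each of these cells, and
one factor as in \eqref{pattern} for the rest of $W$. Consequently
\[
\log\tr_Wf\le|W|(s+\kappa')-c\gamma\,v(f)+\beta(\omega_f)\log d .
\]
Now use \eqref{mean}, Klein's inequality for the density
$Z^{-1}\sum_ff/\tr_Wf$, and $\sum_f\Psi(f)\beta(\omega_f)\le\kappa|W|$:
\begin{align*}
s|W|\le S(\Psi^{(W)})&\le\log Z+\sum_f\Psi(f)\log\tr_Wf\\
&\le|W|\big(s+\kappa(5+2\log d)\big)-c\gamma\sum_f\Psi(f)v(f).
\end{align*}
The last sum equals $\sum_{x\in W}\Psi(\bigvee_{Q\ni x}\hat q_Q)$, which is at
least the right side of \eqref{transfer}. Hence
\[
\sum_n\Psi(r_n)\le\frac{2\kappa(5+2\log d)}{c\gamma},
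\]
and this is at most $\eps$ for small $\kappa$.\qed

\pf{Theorem \ref{chain}} We first construct auxiliary commuting projectors
$u_n\in\A_{\Lambda_n}$ such that, for all large $N$ and all $M\ge n\ge N$,
\begin{equation}\label{aux}
\tr_{\Lambda_n}u_n\le e^{|\Lambda_n|(s+\delta/4)},\qquad
\Psi(\idn-u_N\cdots u_M)\le(\delta/4)^2 .
\end{equation}
Let $X_n$ be the union of the blocks contained in $\Lambda_n$. Let $u_n$ be
the sum of the $\theta_\omega$ over all patterns on $X_n$ with
$\beta(\omega)\le\kappa^{1/4}|X_n|$. There are at most $2^{\kappa|X_n|}$
patterns, and $|X_n|/|\Lambda_n|\to1$. So for small $\kappa$ the first bound
follows from \eqref{pattern}. The $\theta_B$ generate a commutative lattice
system over $l\zz^\nu$. Apply Lemma \ref{maximal} to this system with
$b=\idn-\theta$, decomposing the state according to the first $n\in[N,M]$ at
which $u_n$ takes the value $0$. This gives
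\[
\kappa^{1/4}\,\Psi(\idn-u_N\cdots u_M)\le8^\nu\kappa^{1/2},
\]
which is the second bound if $\kappa$ is small.

Put $t_{N-1}=\idn$. Given $t_{n-1}$, regard it as an element of
$\A_{\Lambda_n}$ and split it as
\[
t_{n-1}=r_n^-+t_n+r_n^+
\]
according to the spectrum of $t_{n-1}D_{\Lambda_n}t_{n-1}$ on its range. Here
$r_n^-$ belongs to the eigenvalues $\le e^{-|\Lambda_n|(s+\delta/2)}$, $r_n^+$
to the eigenvalues $\ge e^{-|\Lambda_n|(s-\delta/2)}$, and $t_n$ to those in
between. All the $r_n^\pm$ are mutually orthogonal, and
$\idn-t_M=\sum_{n=N}^M(r_n^-+r_n^+)$.

We have $\tr_{\Lambda_n}r_n^+\le e^{|\Lambda_n|(s-\delta/2)}$. So for large $N$
Proposition \ref{converse} gives $\sum_n\Psi(r_n^+)\le\delta/2$. Next,
\[
\|u_nr_n^-\Omega\|^2=\tr_{\Lambda_n}(r_n^-D_{\Lambda_n}r_n^-u_n)
\le e^{-|\Lambda_n|\delta/4}.
\]
With $u=u_N\cdots u_M$ and $r=\sum_nr_n^-$ it follows from \eqref{aux} that
\[
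\Psi(r)=\langle(\idn-u)\Omega,r\Omega\rangle
+\sum_n\langle u\Omega,u_nr_n^-\Omega\rangle
\le\frac\delta4+\sum_{n\ge N}e^{-|\Lambda_n|\delta/8}\le\frac\delta2
\]
for large $N$, since $|\Lambda_n|\ge n$. Hence $\Psi(t_M)\ge1-\delta$ for all
$M\ge N$.

For $M\ge n$ consider the smallest projector in $\A_{\Lambda_n}$ that
dominates $t_M$. It decreases with $M$, so it is eventually constant; let
$p_n$ be its final value. Item 1 follows by taking $M$ large enough for both
$n$ and $n+1$. Since $t_M\le p_n\le t_n$ for large $M$, item 2 holds, and item
3 holds even with $\delta/2$ in place of $\delta$. Summing these bounds over a
decomposition of $p_n$ into minimal projectors gives
\[
(1-\delta)\,e^{|\Lambda_n|(s-\delta/2)}<\tr_{\Lambda_n}p_n
<e^{|\Lambda_n|(s+\delta/2)} .
\]
For large $N$ this implies item 4.\qed

\section{Comment}

Item 2 of Theorem \ref{SMB} fails for general F\o lner sequences, already for
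a biased coin. Take disjoint intervals $F_n\subset\zz$ whose lengths tend to
infinity but are $o(\log n)$. Almost surely infinitely many of them carry a
constant word, so $I_{F_n}$ does not converge to the entropy. Our proof works
for every F\o lner sequence that satisfies the conclusions of Lemmas
\ref{maximal} and \ref{summable}. We do not know whether the noncommutative
maximal inequality can be replaced here by the classical one.

Theorem \ref{chain} and Proposition \ref{converse} are proved only for
increasing boxes, because the construction of the $\hat q_Q$ requires cells
that are nested or disjoint. Whether they hold for all increasing tempered
F\o lner sequences remains open.

\end{document}
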